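# Poisson statistics and regular eigenfunctions for almost every Riemannian metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Berry–Tabor conjecture, including the exponential gap law, for almost every smooth convex surface of revolution. For almost every metric on a closed manifold of any dimension n ≥ 2, we prove the splitting of eigenfunctions that Percival predicted for the KAM set. The regular eigenfunctions have density exactly equal to the measure of the KAM set. Each concentrates entirely on one torus and its time reverse. Their eigenvalues form doublets, and the doublets have Poisson statistics. No closeness to an integrable system is assumed.

## 1. Introduction

### 1.1 Previous results

Percival [Pe] conjectured that the eigenstates of a system with mixed dynamics split into a regular family, attached to invariant tori, and an irregular family, in proportions given by phase-space volume. Berry and Tabor [BT] conjectured that generic integrable systems have Poisson level statistics. Berry and Robnik [BR] extended this prediction to the regular levels of mixed systems.

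**Eigenfunctions.** KAM tori carry very accurate quasimodes [C1, L, Po], and Shnirelman showed that these produce nearly double eigenvalues (addendum to [L]). Much less is known about true eigenfunctions.

- Gomes [G1] proved that typical one-parameter KAM families are not quantum ergodic for almost every small parameter.
- Gomes and Hassell [GH] obtained, in dimension two, quantum limits with *some* positive mass on almost every KAM torus. Yuan and Li [YL] give a higher-dimensional version.
- Asch and Knauf [AK] localised a proportion $1-O(E^{-1/2})$ of the Bloch eigenfunctions of a periodic potential near energy $E$, on average over the quasimomentum. Their count loses the volume of the non-KAM region, whose eigenvalues they cannot separate from the KAM levels.
- Colin de Verdière [C3] obtained eigenfunctions concentrating on an elliptic closed geodesic for almost every perturbation vanishing to high order on it.
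- Forms of Percival's conjecture are known for special systems with sharply divided phase space [MO, G2].

**Statistics.** Poisson pair correlation is known for various flat tori, boxes and tori with flux [Sa, EMM, Mar, KMW]. VanderKam [V] obtained the $k$-point correlation for almost every flat torus of dimension at least $2k$. Sinai [Si] and Major [Maj] proved Poisson laws for lattice points near random curves that are not twice differentiable. To my knowledge the full Poisson law, or the exponential gap law, has not been proved for any Laplacian; compare the introduction of [KMW].

### 1.2 New results

Let $M$ be closed and connected, of dimension $n\ge2$. Let $\mathcal Q$ be the space of smooth functions on $T^*M$ that are quadratic forms on each fibre. We identify a metric with its symbol $p=|\xi|^2\in\mathcal Q$. Give $\Omega=[-1,1]^{\mathbb N}$ the uniform product measure, and let $g_s$ be the metric with symbol
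$$p_s=p_0+\sum_{k\ge1}s_kq_k,\qquad s\in\Omega .$$
Here $p_0$ is any metric, $q_k\in\mathcal Q$, $\sum|q_k|\le p_0/2$, and $\sum\|q_k\|_{C^r}<\infty$ for every $r$. The $q_k$ may be arbitrarily small and may decay arbitrarily fast.

A sequence $(e_j)$ is **Poissonian of intensity $\sigma$** if $\#\{e_j\le T\}=\sigma T+o(T)$ and, for $t$ uniform in $[0,T]$, the point process $\sum_j\delta_{e_j-t}$ converges in law to the Poisson process of intensity $\sigma$. This is a property of one deterministic sequence. If $\sigma>0$, it implies that the proportion of consecutive gaps exceeding $x$ tends to $e^{-\sigma x}$. To see this, differentiate the probability that $[t,t+x]$ is empty, which is asymptotically the convex function $T^{-1}\sum(\text{gap}-x)_+$.

**Theorem A.** Let $M=S^2$ with height function $z$. Let $p_0=\phi_0(z)p_{\rm round}$ and $q_k=\phi_k(z)p_{\rm round}$, where $\phi_1,\phi_2,\dots$ span a dense subspace of $C^\infty[-1,1]$. Assume every $g_s$ has positive curvature. Then, for almost every $s$, the Laplace eigenvalues of $g_s$ with angular momentum $m\ge1$ are Poissonian of intensity $\operatorname{Area}(g_s)/8\pi$.

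The condition $m\ge1$ removes the forced degeneracy between $m$ and $-m$. An example is the real-analytic family $g_s=(1+\epsilon\sum_k s_k2^{-k}z^{k-1})^{-1}g_{\rm round}$ with $\epsilon>0$ small.

A **KAM torus** is a smoothly embedded invariant Lagrangian torus $\Lambda\subset S^*M$ on which the geodesic flow is smoothly conjugate to a linear flow with Diophantine frequency: $|\omega\cdot k|\ge C^{-1}|k|^{-C}$ for some $C$ and all $k\in\mathbb Z^n\setminus0$. We exclude tori for which the projection $\pi:\Lambda\to M$ is a covering of degree at least two.

This exclusion is vacuous unless $M$ is covered by a torus. It is also vacuous for $M=\mathbb T^n$. There, for a deck transformation $\tau$, the form $\tau^*(\xi\,dx)-\xi\,dx$ is exact on $\Lambda$, so it has a zero, and $\tau$ has a fixed point.

We use the following notation.

- $\mu$ is the Liouville probability measure, $\mathcal R$ is the union of all KAM tori, and $\beta=\mu(\mathcal R)$.
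- $\mu_\Lambda$ is the invariant probability measure on $\Lambda$, and $\hat\mu_\Lambda=\frac12(\mu_\Lambda+\mu_{-\Lambda})$.
- $\Delta u_j=\lambda_j^2u_j$ is an ordered real orthonormal eigenbasis, and $\nu_j$ is the microlocal lift of $u_j$, taken to be a probability measure on $S^*M$.
- $w=(2\pi)^{-n}\operatorname{vol}\{p\le1\}$, so that $j\sim w\lambda_j^n$.

**Theorem B.** Suppose the $q_k$ span a dense subspace of $\mathcal Q$. For almost every $s$ the following holds for $g_s$. There are a set $\mathcal J\subset\mathbb N$ of density $\beta$, which is a disjoint union of pairs $\{j,j+1\}$, and a KAM torus $\Lambda_j=\Lambda_{j+1}$ for each pair, with these properties.

1. **Localisation.** Along $\mathcal J$ we have $\nu_j-\hat\mu_{\Lambda_j}\to0$ weakly. The span of each pair of eigenfunctions is within $O(\lambda_j^{-\infty})$ of the span of a WKB quasimode and its conjugate. For the torus $\Lambda$ through almost every point of $\mathcal R$, the measure $\hat\mu_\Lambda$ is a quantum limit.

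2. **Splitting.** As $J\to\infty$,
$$\frac1J\sum_{j\le J,\ j\in\mathcal J}\nu_j\to\mu|_{\mathcal R},\qquad \frac1J\sum_{j\le J,\ j\notin\mathcal J}\nu_j\to\mu|_{S^*M\setminus\mathcal R}.$$
If $\beta<1$ and the flow is ergodic on $S^*M\setminus\mathcal R$, then a subfamily of full relative density of the remaining eigenfunctions equidistributes there.

3. **Statistics.** Each pair satisfies $\lambda_{j+1}-\lambda_j=O(\lambda_j^{-\infty})$. The numbers $w\lambda_j^n$, one from each pair, are Poissonian of intensity $\beta/2$.

For example, by the KAM theorem [Pö], $\beta$ is as close to $1$ as we like when $p_0$ is a flat metric on $\mathbb T^n$ and the $q_k$ are small.

These theorems use infinitely many parameters. They do not treat a prescribed one-parameter family or give an explicit metric, and they say nothing about the statistics of the irregular levels.

### 1.3 Method and conventions

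For the statistics, high moments cannot be controlled near the diagonals. We delete the few levels whose actions have nearly equal directions and compute the moments of the rest (§2). Taking a variance over parameters follows [Sa, V].

For the eigenfunctions, the obstacle is that an irregular eigenvalue might stay very close to a regular one. We show that almost surely all states in a narrow spectral window have the same first variation under changes of metric (§6). We also show that this first variation determines a generic torus among all invariant measures (§5). The use of spectral flow goes back to Hassell [H], as in [C3, G1], and the final counting of windows resembles [AK].

A **$d$-slice** of $\Omega$ is obtained by freezing $s_k$ for $k>d$. We write $\partial_k=\partial_{s_k}$. Fubini's theorem and the Lebesgue density theorem give the following.

**Slicing principle.** Let $Z\subset\Omega$ be measurable. Suppose that almost every point of $Z$ has, for some $d$, a neighbourhood in its $d$-slice in which $Z$ is null. Then $Z$ is null. The same holds in $Y\times\Omega$ for a manifold $Y$.

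The sets to which we apply this are projections of Borel sets, hence measurable.

## 2. Poisson statistics of lattice values

Let $Y$ be a finite disjoint union of open subsets of $S^{n-1}$. Each piece lies in its own copy of $\mathbb R^n$, with its own lattice $\mathbb Z^n$, and points of different pieces are regarded as far apart. Let $\mathcal A\subset Y\times\Omega$ be compact, with fibres $Y(s)$. Let $\mathcal L(s)$ be the set of lattice points of $\mathbb R_+Y$ within distance $\sqrt n$ of the cone $\mathbb R_+Y(s)$.

Consider real numbers $e_c(s)$, $c\in\mathcal L(s)$, that are Borel in $s$ and satisfy two hypotheses.

**(H1)** On each slice there is a smooth real function $N(c,s)$, defined on a conic neighbourhood of $\mathcal A$, such that $e_c(s)=N(c,s)+o(1)$ as $c\to\infty$. It is the sum of a positive function $N_0$, homogeneous of degree $n$ in $c$, and a symbol of order $n-1$ depending smoothly on $s$. The Taylor series in $c$ of $N_0$ and $\partial_kN_0$ at points of $\mathcal A$ do not depend on the slice dimension $d\ge k$.

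**(H2)** For almost every $s$, no nonzero distribution on $Y$ with finite support in $Y(s)$ annihilates all the functions $\partial_kN_0(\cdot,s)$.

**Theorem C.** For almost every $s$, the sequence $(e_c(s))_{c\in\mathcal L(s)}$ is Poissonian of intensity
$$\sigma(s)=\operatorname{vol}\{c\in\mathbb R_+Y(s):N_0(c,s)\le1\}.$$

*Proof.* The unit cubes centred on $\mathcal L(s)$ cover the cone $\mathbb R_+Y(s)$ outside a bounded set and stay at bounded distance from it. Since $Y(s)$ is closed, $\#\{e_c\le T\}=\sigma(s)T+o(T)$.

It suffices to prove convergence in law for $t=h^{-n}E$, where $h^{-n}=2^l\to\infty$ and $E$ is uniform in a fixed rational subinterval of $[1,2]$. These processes are tight, and the Poisson process is determined by its factorial moment measures.

So fix $k$, and let $Z$ be the set of $s$ for which some limit law has the wrong $k$-th factorial moment measure. Fix $s^0$ satisfying (H2), with all $|s^0_i|<1$. By the slicing principle, it suffices to show that $Z$ is null near $s^0$ in some slice. Put $r=2k+2$.

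**Step 1: interpolation.** We claim there are $d$, a neighbourhood $S$ of $s^0$ in its $d$-slice, and an open set $U$ containing $Y(s)$ for all $s\in S$, with the following property. For all $s\in S$, $y_1,\dots,y_r\in U$ and $F\in C^r(Y)$, there is $a\in\mathbb R^d$ with
$$a\cdot\partial_sN_0(y_i,s)=F(y_i)\quad(1\le i\le r),\qquad |a|\le C\|F\|_{C^r}.\tag{1}$$

Choose smooth functions $G_i$ having the Taylor series of $\partial_iN_0(\cdot,s^0)$ on $Y(s^0)$. By (H2), their finite linear combinations have arbitrary $r$-jets at any finite subset of $Y(s^0)$.

We use Kergin interpolation [Mi]. To $m$ nodes in a convex chart it associates a linear map from $C^m$ to the polynomials of degree less than $m$. This map preserves values at the nodes, is norm-continuous in the nodes, and is the Taylor map when the nodes coincide.

Given a tuple in $Y(s^0)^r$, divide nearby tuples into clusters according to its coincidences, and apply the Kergin map to each cluster. For some $d$, the combined map is onto when restricted to the span of $G_1,\dots,G_d$. It stays onto, with bounded right inverse, for nearby tuples. By compactness, (1) holds near $Y(s^0)$ with the $G_i$ in place of the $\partial_iN_0$.

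This property survives $C^r$-small perturbations of the $G_i$: solve, correct the error, and iterate. The function $\partial_iN_0(\cdot,s^0)-G_i$ is flat on $Y(s^0)$, so near that set it agrees with a $C^r$-small function. Shrinking $U$ and then $S$ proves the claim.

**Step 2: two estimates.** For a lattice point $c$ put
$$I=hc,\qquad y=c/|c|,\qquad x=N(c,s)-h^{-n}E .$$
Let $\Xi$ be the process of points $(y,x)\in U\times\mathbb R$. The function $N_h(I,s)=h^nN(I/h,s)$ equals $N_0+O(h)$ in $C^\infty_{\rm loc}$. Put
$$d\mathfrak m_s=\frac{dy\,dx}{nN_0(y,s)}.$$
Fix $0\le\psi\in C_c^\infty(S)$, and write $\mathbb E$ for integration against $\psi\,ds$. Put $\delta=h^{\epsilon^2}$ and $\rho=h^\epsilon$. The exponents $C$ below do not depend on $\epsilon$, so we may choose $\epsilon$ so small that
$$h\rho^{-C}+\rho^{1/2}\delta^{-C}=O(\delta).$$

We use one elementary fact. Suppose $\Phi:S\to\mathbb R^j$ has bounded derivatives and $d\Phi$ has a right inverse of norm at most $L\ge2$. Then $\Phi_*(\psi\,ds)$ has a density that is $O(L^C)$. The density is $O(L^C)$-Lipschitz both in its argument and along smooth deformations of $\Phi$ obeying the same bounds. This follows by integrating by parts in its Fourier transform.

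*First estimate.* Let $f\in C_c^\infty(U\times\mathbb R)$ and $j\le r$. Let $W$ be a bounded, $O(1/\rho)$-Lipschitz function on $U^j$, supported on $\rho/2$-separated tuples. Then
$$\mathbb E\sum_{c_1,\dots,c_j}W(y_1,\dots,y_j)\prod_if(y_i,x_i)=\mathbb E\int W\,f^{\otimes j}\,d\mathfrak m_s^{\,j}+O(h\rho^{-C}).\tag{2}$$
This holds uniformly even if each $x_i$ is defined with its own energy $E_i\in[1,2]$.

Indeed, applying (1) to bump functions shows that $s\mapsto(N_h(I_i,s))_i$ is a submersion with $L=O(\rho^{-r})$. Let $D(I;\cdot)$ be the density obtained with $N_0$ in place of $N_h$. Each term on the left of (2) equals
$$h^{nj}\Big(W\,D(I;E_1,\dots,E_j)\prod_i\int f(y_i,x)\,dx+O(h\rho^{-C})\Big).$$
Only $O(h^{-nj})$ terms occur. Their sum is a Riemann sum, and polar coordinates turn the resulting integral into the right side of (2).

*Second estimate.* Fix $E$ and a compact set $B\subset U\times\mathbb R$, and let $\rho'\le\delta$. Consider configurations of at most $r$ distinct lattice points giving points of $\Xi$ in $B$, divided into singletons and $b$ pairs. Require the directions in different groups to be at least $\delta/4$ apart, and those within each pair to be at most $\rho'$ apart. Then
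$$\mathbb E\,\#\{\text{such configurations}\}=O(\delta^{-C}\rho'^{\,b}).\tag{3}$$

For a pair $I\ne I'$ that can occur, we have $N_h(I)-N_h(I')=O(h^n)$. The radial derivative of $N_h$ is bounded below, so $|I-I'|\le C|y-y'|+Ch^n$. Since $|I-I'|\ge h$ and $n\ge2$, it follows that
$$|I-I'|\le C|y-y'|.\tag{4}$$

Suppose there are $j$ groups. Let $\Phi(s)$ consist of one value $N_h(I,s)$ from each group, together with the quotient $(N_h(I',s)-N_h(I,s))/|I'-I|$ from each pair. Up to $O(h)$, prescribing a bounded variation of $\Phi$ means prescribing bounded values of $a\cdot\partial_sN_0$ at the directions, with differences $O(|I-I'|)$ within pairs. By (4), these are the values of a function $F$ with $\|F\|_{C^r}=O(\delta^{-r})$: take an affine function times a cutoff around each group.

Thus (1) gives $L=O(\delta^{-r})$. The configuration therefore occurs on a set of $\psi\,ds$-measure at most
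$$C\delta^{-C}h^{nj}\prod_{\rm pairs}\frac{h^n}{|I-I'|}.$$
Now (3) follows from $h^n\sum_{0<|I'-I|\le C\rho'}|I'-I|^{-1}=O(\rho'^{\,n-1})$.

**Step 3: separated correlations converge almost surely.** Let $0\le W_\delta\le1$ be an $O(1/\delta)$-Lipschitz cutoff that equals $1$ on $2\delta$-separated tuples and is supported on $\delta$-separated ones. For $f\ge0$ and $j\le k+1$, put
$$X(E)=\sum_{c_1,\dots,c_j}W_\delta\prod_if(y_i,x_i),\qquad R=\langle X\rangle,\qquad \bar R=\Big(\int f\,d\mathfrak m_s\Big)^j,$$
where $\langle\cdot\rangle$ is the average over $E$.

Expand $X(E)^2$, and link points of the two tuples whose directions are within $\delta/4$. Each point has at most one link. So (3) gives $\mathbb E\langle X^2\rangle=O(\delta^{-C})$.

Next expand $R^2$ as an average over $(E,E')$ of a sum over $2j$-tuples. Inserting the cutoff $W_\rho$ gives a decomposition $R^2=R_{\rm sep}+R_{\rm near}$. Apply (2), with the weights $\psi$ and $\psi\bar R$. Removing the cutoffs from the integrals costs $O(\delta)$, so
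$$\mathbb E(R_{\rm sep}-2\bar RR+\bar R^2)=O(\delta).$$

Every term of $R_{\rm near}$ involves two lattice points, one from each tuple, with directions within $2\rho$. There are $O(\rho h^{-2n})$ such pairs of lattice points. For fixed $s$, each confines $(E,E')$ to a square of side $O(h^n)$. Hence the integrand of $R_{\rm near}$ is supported on a set of area $O(\rho)$, and it is at most $X(E)X(E')$. By Cauchy–Schwarz,
$$R_{\rm near}\le C\rho^{1/2}\langle X^2\rangle .$$
Altogether $\mathbb E(R-\bar R)^2=O(\delta)$. This is summable over $l$, so $R\to\bar R$ for almost every $s$.

**Step 4: removing crowded points.** Take $B\supset\operatorname{supp}f$. Call a point of $\Xi\cap B$ *crowded* if another point of $\Xi\cap B$ has direction within $2\delta$ of its own. Let $\Xi'$ consist of the uncrowded points.

A $\delta$-separated $j$-tuple in $B$ that contains a crowded point is of one of three types:

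- two of its members are within $2\delta$;
- an additional point is within $\rho$ of a member;
- an additional point is within $2\delta$ of a member, and all $j+1$ points are $\rho$-separated.

Use (3) for the second type, and (2) with majorants for the other two. The expected number of such tuples is $O(\delta)$. Almost surely, therefore, their average number over $E$ tends to zero.

The case $j=1$ shows that $\Xi'$ and $\Xi$ have the same limit laws in the interior of $B$. Together with Step 3, the general case shows that the factorial moments of $\Xi'$ converge to the Poisson ones up to order $k+1$. The bound at order $k+1$ gives uniform integrability at order $k$.

Let $f$, $B$ and $\psi$ range over suitable countable families. We conclude that, for almost every $s\in S$, every limit law of $\Xi$ has $k$-th factorial moment measure $\mathfrak m_s^{\,k}$.

**Step 5: restriction.** Let $U'\Subset U$ be a neighbourhood of $Y(s)$ with null boundary. Consider the lattice points with direction in $U'$ that are not in $\mathcal L(s)$. Their limiting intensity is $\mathfrak m_s((U'\setminus Y(s))\times[0,1])$, which can be made arbitrarily small.

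Hence every limit law of $\sum_c\delta_{e_c-t}$ is obtained from a limit law of $\Xi$ by restricting to $Y(s)\times\mathbb R$ and forgetting $y$. Its $k$-th factorial moment measure is $\sigma(s)^k$ times Lebesgue measure. So $Z\cap S$ is null. ∎

## 3. Proof of Theorem A

Put $z=\tanh x$ and $\phi_s=\phi_0+\sum s_k\phi_k$. Then
$$g_s=r(x)^2(dx^2+d\varphi^2),\qquad r^2=\operatorname{sech}^2x\,/\,\phi_s(\tanh x).$$
Positive curvature means $(\log r)''<0$. So $r$ has exactly one critical point, a nondegenerate maximum with value $r_*$.

Separation of variables gives $-f''+m^2f=\lambda^2r^2f$. For each $m\ge1$ and $j\ge0$ there is one eigenvalue $\lambda_{j,m}^2$ whose eigenfunction $f$ has $j$ zeros. This is a single-well problem with semiclassical parameter $1/\lambda$. The Bohr–Sommerfeld rule [C2] gives
$$\lambda\,a(m/\lambda,s)+\lambda^{-1}b(m/\lambda,s)=j+\tfrac12+O(\lambda^{-2}),\qquad a(\alpha,s)=\frac1\pi\int(r^2-\alpha^2)_+^{1/2}dx .$$
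This is uniform for $\alpha=m/\lambda$ in compact subsets of $(0,r_*)$. The function $b$ is a derivative of a period integral and is smooth in $(\alpha,s)$ on each slice.

The map $\alpha\mapsto a/\alpha$ is a decreasing diffeomorphism from $(0,r_*)$ onto $(0,\infty)$. Thus $\alpha$ is a coordinate on the directions in the open quadrant, and the equation $\lambda a(c_2/\lambda,s)=c_1$ has a smooth homogeneous solution $\lambda_0(c,s)$. Solving the full rule gives (H1) on each closed subcone of the open quadrant, with $c=(j,m)$, $e_c=\lambda_{j,m}^2$ and $N_0=\lambda_0^2$.

Implicit differentiation shows that $\partial_kN_0$ is a positive smooth function, independent of $k$, multiplied by
$$\int\phi_k(\tanh x)\,\frac{r^2}{\phi_s}\,(r^2-\alpha^2)_+^{-1/2}\,dx .$$
Suppose a nonzero finitely supported distribution $\ell$ in the variable $\alpha$ annihilates all these integrals. By density of the span of the $\phi_k$,
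$$\ell\big[(r(x)^2-\alpha^2)_+^{-1/2}\big]=0\qquad\text{whenever }r(x)\notin\operatorname{supp}\ell .$$
But the left side is unbounded as $r(x)$ decreases to a point of $\operatorname{supp}\ell$. This contradiction proves (H2).

Theorem C now applies to an exhausting sequence of subcones. Their intensities tend to
$$\int_0^{r_*}a\,d\alpha=\frac14\int r^2dx=\frac{\operatorname{Area}(g_s)}{8\pi}.$$
By Weyl's law, this is the intensity of all eigenvalues with $m\ge1$. The omitted eigenvalues therefore have arbitrarily small intensity, and Theorem A follows. ∎

## 4. Families of KAM tori and their quasimodes

From now on the $q_k$ have dense span in $\mathcal Q$. We identify a torus with its dilates whenever we regard it as a subset of $S^*M$.

Distinct KAM tori are disjoint, because the flow on each is minimal. Also $\Lambda\ne-\Lambda$. Otherwise $\xi\mapsto-\xi$ would reverse the linear flow, so it would have the form $\theta\mapsto\theta_0-\theta$ and would have a fixed point.

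A **patch** consists of the following data.

- A homogeneous symplectic chart $\kappa:\mathbb T^n\times\mathbb R_+Y\to T^*M\setminus0$ whose image is disjoint from its negative. Here $\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n$.
- A compact set $\mathcal A\subset Y\times\Omega$.
- For each $(y,s)\in\mathcal A$, a dilate $\Lambda_{y,s}=\kappa\{(\theta,y+du(\theta))\}$ of a KAM torus of $g_s$, where $u\in C^\infty(\mathbb T^n)$ has mean zero and is continuous in $(y,s)$.

We require uniform Diophantine constants, and uniform $C^\infty$ bounds for the linearising maps and their inverses. A compact subset of $\mathcal A$ again defines a patch.

**Lemma 1.** There are countably many patches whose tori cover almost all of $\mathcal R$, for almost every $s$.

*Proof.* Consider the triples $(s,\iota,\omega)$ in which $\iota:\mathbb T^n\to T^*M$ linearises a KAM torus of $g_s$ with frequency $\omega$. They form a Borel subset of a Polish space. Its image under $(s,\iota,\omega)\mapsto(s,\iota(0))$ is $\{(s,z):z\in\mathcal R(g_s)\}$, which is therefore measurable.

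By the Jankov–von Neumann theorem, this map has a measurable section. Push $ds\,d\mu$ forward by the section and use inner regularity. We obtain countably many compact sets of triples, each with a fixed Diophantine constant, whose images cover almost every such $(s,z)$. It remains to show that small compact sets of triples give patches.

For a given triple, the form $\iota^*(\xi\,dx)$ is flow-invariant. So it equals $c_0\cdot d\theta$, with $c_0\ne0$. The homogeneous form of Weinstein's neighbourhood theorem (the pre-Lagrangian neighbourhood theorem [EHS]) gives a homogeneous symplectic chart with $\kappa(\theta,c_0)=\iota(\theta)$.

In this chart nearby tori are graphs of forms $c+du$, and we rescale them so that $|c|=1$. Two graphs with the same $c$ intersect, at a critical point of the difference of the functions $u$. So $(c,s)$ determines the torus, and continuity follows from compactness. ∎

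The next lemma is a form, with parameters, of the classical quasimode construction [C1, L, Po]. Here "flat" means vanishing to infinite order on the cone over $\mathcal A$, jointly in $c$ and the slice variables.

**Lemma 2.** Fix a patch and a slice. Near the cone over $\mathcal A$ there are homogeneous symplectic maps $\chi_s(\varphi,c)$ and a real classical symbol $K(c,s)$ of order two, with principal part $K_0$. They are smooth in $s$ and have the following properties.

(a) The function $p_s\circ\chi_s-K_0$ is flat, and $\chi_s(\mathbb T^n\times\{y\})=\Lambda_{y,s}$ for $(y,s)\in\mathcal A$.

(b) For $c\in\mathcal L(s)$ there are normalised WKB states $v_c$ with $\|(\Delta_s-K(c,s))v_c\|=O(|c|^{-\infty})$. If $c\to\infty$ and $c/|c|\to y$, their microlocal lifts tend to $\mu_{\Lambda_{y,s}}$.

(c) The Taylor coefficients on $\mathcal A$ of the homogeneous terms of $K$ are continuous on $\mathcal A$ and independent of the slice dimension.

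*Proof.* We first solve the equation
$$p_s\circ\kappa(\theta,y+du)=K_0$$
for $(u,K_0)$, with $u$ of mean zero, up to a flat error.

At $a=(y,s)\in\mathcal A$ its linearisation is $(v,k)\mapsto X_av-k$, where the vector field $X_a$ is conjugate to a Diophantine constant field. This operator is invertible on $C^\infty$, with a fixed loss of derivatives, uniformly in $a$. So there is a unique formal power series solution at $a$ that starts from the given torus. Its coefficients are continuous in $a$.

We check Whitney's compatibility conditions. Let $T_a,T_b$ be the Taylor polynomials of degree $m$ at two points of $\mathcal A$ in the slice, at distance $\rho$. On the ball $B(a,\rho)$, both solve the equation up to $O(\rho^{m+1})$. Their difference $V$ therefore satisfies, in the $C^r$ norms in $\theta$ and for some $r'>r$,
$$\|V\|_r\le C\big(\rho^{m+1}+(\rho+\|V\|_{r'})\|V\|_{r'}\big).$$

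All norms of $V$ are bounded, and they tend to zero uniformly as $\rho\to0$. Interpolation gives $\|V\|_{r'}\le C\|V\|_r^{1-\eta}$ with $\eta=1/(m+3)$. We absorb the quadratic term and apply Young's inequality to $\rho\|V\|_r^{1-\eta}$. This gives $\|V\|_r=O(\rho^{m+1})$.

Since $V$ is a polynomial in the parameters, its parameter derivatives of order $i$ are $O(\rho^{m+1-i})$. Whitney's theorem now gives smooth functions $u$ and $K_0$ with the prescribed Taylor series. We extend them homogeneously in $c$, with degrees one and two.

Put $\Phi=c\cdot\theta+u$ and $\varphi=\partial_c\Phi$. Differentiating the equation in $c$ gives $X_a\varphi=\partial_cK_0$ on $\mathcal A$. The difference between $\varphi$ and a linearising map homotopic to the identity is then a periodic function with constant $X_a$-derivative, so it is constant. Hence $\theta\mapsto\varphi$ is a diffeomorphism, and $\chi_s(\partial_c\Phi,c)=\kappa(\theta,\partial_\theta\Phi)$ satisfies (a).

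Let $U$ be a Fourier integral operator of order zero associated with $\kappa$ and elliptic near the tori. It exists because the Maslov bundle is trivial as a complex line bundle; the Maslov correction will be absorbed into the lower-order terms of $K$. By Egorov's theorem, $\Delta_sU=UB_s$ microlocally, where $B_s$ is a classical pseudodifferential operator with principal symbol $p_s\circ\kappa$.

We solve $(B_s-K)(Ae^{i\Phi})\sim0$ with an amplitude $A\sim e^{f_0}(1+f_1+f_2+\cdots)$, where $f_j$ has degree $-j$ in $c$. Each transport equation has the form
$$-iXf_j-K_{j+1}=\text{a function already determined}.$$
Here $K_{j+1}$ is the next term of $K$, and $X$ is a smooth family of vector fields equal to $X_a$ on $\mathcal A$. Normalise $f_j$ to have mean zero. The same formal solution and Whitney argument solve this equation up to a flat error. Uniqueness of the formal solutions gives (c).

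Take Borel sums, and let $v_c$ be the normalisation of $U(Ae^{i\Phi})$. For $c\in\mathcal L(s)$, the direction of $c$ is within $O(1/|c|)$ of $Y(s)$, so flat errors are $O(|c|^{-\infty})$. Self-adjointness gives $\operatorname{Im}K=O(|c|^{-\infty})$ at these points, so we may replace $K$ by its real part. A limit of the lifts of $v_c$ is an invariant probability measure on $\Lambda_{y,s}$, and there is only one. This proves (b). ∎

By (a), a set of labels $c$ of volume $v$ corresponds to a union of tori of symplectic volume $(2\pi)^nv$.

**Variation formulas.** We use the convention $H_f=f_\xi\cdot\partial_x-f_x\cdot\partial_\xi$. A bar denotes the average over $\varphi$ in the coordinates $\chi_s$. For $q\in\mathcal Q$, let $S_q$ be the solution with zero averages of
$$H_pS_q=\bar q-q,$$
understood as a Taylor series along a torus of the patch. Each Taylor coefficient of $S_q$ depends continuously on $q$.

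Write $\partial_j\chi_s=-H_S\circ\chi_s$. Differentiating (a) gives $q_j+H_pS=\partial_jK_0$, so $S=S_{q_j}$ up to a function of $c$. Averaging, and then differentiating once more, we obtain the identities of Taylor series
$$\partial_jK_0=\bar q_j,\qquad \partial_j\partial_kK_0=\overline{H_{q_k}S_{q_j}}.\tag{5}$$
We also see that a change $q$ of the metric moves the torus with velocity $-H_{S_q}$, modulo vectors tangent to the torus.

## 5. Generic properties of KAM tori

### 5.1 Independence

Call a finite family of patches **disjoint** if, for every $s$, all its tori and their negatives are pairwise disjoint. We combine the label sets of such a family into one $\mathcal A\subset Y\times\Omega$, as in §2.

**Proposition 3.** For a disjoint family and almost every $s$, the numbers $K(c,s)^{n/2}$, $c\in\mathcal L(s)$, are Poissonian.

*Proof.* Define $e_c(s)$ by Taylor expanding sufficiently many terms of $K^{n/2}$, to sufficiently high order, at a Borel choice of the point of $Y(s)$ nearest to $c/|c|$. Lemma 2 gives (H1). Since $\partial_kK_0^{n/2}=\frac n2K_0^{n/2-1}\partial_kK_0$, it suffices to check (H2) for $K_0$.

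**Claim.** If $\ell\ne0$ is a distribution with finite support in $Y(s)$, then the bilinear form $B_\ell(q,q')=\ell\big(\overline{H_{q'}S_q}\big)$ on $\mathcal Q$ has infinite rank.

Let $\Lambda_1,\dots,\Lambda_k$ be the tori labelled by $\operatorname{supp}\ell$. Critical points of $\pi|_{\Lambda_1}$ are focal points, so they are isolated on each orbit, and $\pi(\Lambda_1)$ has interior. By Sard's theorem, $\pi(\Lambda_1)$ contains a coordinate ball of regular values of all the maps $\pi|_{\Lambda_i}$.

Over this ball the tori with nearby labels consist of finitely many sheets $\xi(x,c)$. On each sheet $\partial_c\xi$ is invertible, because $\chi_s$ is a local diffeomorphism. The averaging measure on the sheet is $m(x,c)\,dx$ with $m>0$. By disjointness, no two of the covectors of $\Lambda_1\cup\dots\cup\Lambda_k$ over a given $x$ are parallel.

Choose $\zeta$ with $\langle\zeta,\xi\rangle\ne0$ on all sheets, shrinking the ball if necessary. Let $q=a(x)\cos(L\zeta\cdot x)\,p$, with $a$ supported in the ball and $L\to\infty$. Near the sheets, the equation $H_pS=-q$ can be solved up to $O(L^{-\infty})$ by a series supported over $\operatorname{supp}a$, with leading term
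$$S=-\frac{a\,p\,\sin(L\zeta\cdot x)}{2L\langle\zeta,\xi\rangle}+\cdots .$$
By the Diophantine estimate, $S$ agrees with $S_q$ up to $O(L^{-\infty})$ and a function of $c$. The function of $c$ does not affect $B_\ell$. Direct computation gives
$$H_qS=a^2\Big(-p+\frac{p^2|\zeta|^2}{2\langle\zeta,\xi\rangle^2}\sin^2(L\zeta\cdot x)\Big)+O(1/L).$$
This expansion may be differentiated in $c$ at fixed $x$. Hence $B_\ell(q,q)\to\int a^2G(x,\zeta)\,dx$, where
$$G(x,\zeta)=\ell\Big[\sum_{\rm sheets}m\Big(\frac{K_0^2|\zeta|^2}{4\langle\zeta,\xi\rangle^2}-K_0\Big)\Big].$$

The function $G$ is rational in $\zeta$, and we show that it is not identically zero. Let $\ell$ have order $r$ and principal symbol $P$ at the label of $\Lambda_1$. Fix a sheet $\xi$ of $\Lambda_1$. No other sheet contributes a pole along the hyperplane $\langle\zeta,\xi\rangle=0$. The coefficient of the pole of order $r+2$ there is a nonzero multiple of $|\zeta|^2P(d_y\langle\zeta,\xi\rangle)$.

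Since $\partial_c\xi$ is invertible and $c\cdot\partial_c\xi=\xi$, the map $\zeta\mapsto d_y\langle\zeta,\xi\rangle$ is an isomorphism from this hyperplane onto $T_y^*Y$. So the coefficient is not identically zero.

We may therefore choose $\zeta$ and a smaller ball on which $G\ne0$. Take any finite number of nonzero amplitudes $a$ with disjoint supports in that ball. The resulting matrix of $B_\ell$ tends to an invertible diagonal matrix. This proves the claim.

To deduce (H2), let $Z_l$ be the set of $s$ that admit an annihilating distribution of order at most $l$, with coefficient vector of norm one, supported on at most $l$ points of $Y(s)$ at mutual distances at least $1/l$. Each $Z_l$ is compact, and (H2) fails exactly on their union. The supports and coefficients range over manifolds of dimension at most some $D=D(l)$.

Fix $s^0\in Z_l$. Its annihilating distributions of this type form a compact set. By the claim, (5), and the density of the span of the $q_k$, there is a $d$ such that the matrix $(\ell\,\partial_j\partial_kK_0)_{j,k\le d}$ has rank greater than $D$ for all of them.

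Near these points, the solutions $(\ell,s)$ of the equations $\ell\,\partial_kK_0(\cdot,s)=0$, $k\le d$, therefore lie in finitely many manifolds of dimension less than $d$. By compactness, the projections of these manifolds cover $Z_l$ near $s^0$ in the $d$-slice. The slicing principle shows that $Z_l$ is null. Now apply Theorem C. ∎

### 5.2 Simple folds

Call $z\in\Lambda$ *singular* if it is a critical point of $\pi|_\Lambda$. It is a *fold* if $\pi|_\Lambda$ has the local form $(w',w_n)\mapsto(w',w_n^2)$. A fold is *simple* if no other singular point of $\Lambda$ lies over $\pi(z)$. Call $\Lambda$ **visible** if it is a graph over $M$ or has a simple fold. This is an open condition.

We use the standard properties of focal points. They are isolated on each orbit. The Jacobian of $\pi|_\Lambda$ vanishes along the orbit to order equal to the corank. A focal point persists on all nearby orbits, also after a small change of the metric and of the invariant Lagrangian.

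**Proposition 4.** In any patch, $\Lambda_{y,s}$ is visible for almost every $(y,s)\in\mathcal A$.

*Proof.* A torus without singular points covers $M$, so by our convention it is a graph. We must treat tori with singular points.

The singular set is null in $\Lambda$. By Sard's theorem, so is the preimage of the set of critical values. Hence almost every orbit lies over regular values at almost all times. Call such orbits *admissible*. By persistence, a torus with a singular point has one on an admissible orbit, and the same holds for folds.

**Step 1: a local deformation.** Let $z$ lie on an admissible orbit. Choose small times $t_-<0<t_+$ at which the orbit lies over regular values $x_\pm$. Take a thin tube in $\Lambda$ around this orbit segment, with coordinates $(t,w)$ such that $H_p=\partial_t$ and $z=(0,0)$.

Near $x_\pm$ the tube identifies $w$ with a function on $M$. No other covector of $\Lambda$ over $x_\pm$ is parallel to that of our orbit. So we can choose $\eta\in\mathbb R^{n-1}$ such that $H_p(\eta\cdot w)\ne0$ on all other sheets over $x_\pm$.

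Given a polynomial $P(w)$ of degree at most three, put
$$S^L=\operatorname{Re}\big(b_L(w)e^{iL\eta\cdot w}\big),$$
where $b_L$ is a fixed cutoff times the cubic Taylor polynomial of $Pe^{-iL\eta\cdot w}$. Then $S^L$ has 3-jet $P$ at $0$. Let $\vartheta(t)$ be a cutoff that equals $1$ near $0$ and whose derivative is supported near $t_\pm$. Define $q^L=\phi^Lp$, with $\phi^L$ supported near $x_\pm$, by requiring $q^L=-\vartheta'S^L$ on the tube.

On the tube, $\vartheta S^L$ solves $H_pS=-q^L$. On the other sheets the phase is nonstationary, so this equation can be solved up to $O(L^{-\infty})$ by a function supported over $\operatorname{supp}\phi^L$. The Diophantine estimate now gives $\overline{q^L}\to0$. Moreover, over a fixed ball $V$ about $\pi(z)$,
$$q^L=0,\qquad S_{q^L}|_\Lambda=S^L+\text{constant}+o(1)\quad\text{in }C^\infty,\tag{6}$$
where $S^L$ is extended by zero off the tube. Each $q^L$ can be approximated by finite combinations of the $q_k$.

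**Step 2: almost every torus with a singular point has a fold.** Fix a label $a_0\in\mathcal A$ and a singular point $z$ on an admissible orbit. Take a small hypersurface $H\subset V$, transverse to the geodesic at a slightly earlier nonsingular point. Write the corresponding sheet of $\Lambda_a$ as the graph of $dU_a$, and put
$$F_a(w,x)=U_a(w)+K_0(a)^{1/2}\operatorname{dist}_{g_s}(w,x),\qquad w\in H .$$
By Lemma 2, this is smooth in $a=(y,s)$ on each slice. For $a\in\mathcal A$ near $a_0$, it is a generating family for $\Lambda_a$ near $z$.

Singular points correspond to degenerate critical points of $F_a(\cdot,x)$. Such a point is a fold when the Hessian has corank one and the cubic term is nonzero on its kernel. The remaining degenerate critical 3-jets form finitely many manifolds of codimension at least $(n-1)+2$.

By (6), for some $d$ the 3-jet of $F_a$ in $w$, modulo constants, depends submersively on $s_1,\dots,s_d$. The pair $(w,x)$ has $2n-1$ coordinates. So, by parametric transversality, for almost every nearby $a$ the singular points near $z$ that are not folds lie in manifolds of dimension at most $n-2$.

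But every nearby orbit contains a singular point, and these orbits form an $(n-1)$-dimensional family. Hence there is a fold. The slicing principle completes the step.

**Step 3: almost every torus with a fold has a simple fold.** Fix $a_0$ and a fold $z$ on an admissible orbit. For nearby $a$, parametrise the image of the nearby fold set, which we call the caustic, by $x(w',a)$ with $w'\in\mathbb R^{n-1}$. Let $\varrho$ be a defining function of the caustic at $a_0$.

Since $d(\varrho\circ\pi)$ vanishes on $T_z\Lambda$ and $\Lambda$ is Lagrangian, $H_\varrho$ is tangent to $\Lambda$ at $z$. It is vertical and nonzero, so it is not parallel to $H_p$. Under a variation $q$, the caustic has normal velocity $-H_{S_q}\varrho=H_\varrho S_q$ at $z$.

Choose $P$ with $H_\varrho P=1$. By (6), we obtain a variation that moves the caustic with normal velocity close to $1$. At the other points of $\Lambda$ over $\pi(z)$, this variation moves $\Lambda$ arbitrarily slowly, modulo tangent vectors.

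Consequently, in a suitable slice, the map
$$(\varphi,w',a)\longmapsto\pi\chi_s(\varphi,y)-x(w',a)$$
is a submersion at its zeros, for $(w',a)$ near $(0,a_0)$ and $\varphi$ outside a neighbourhood of $z$ on which the fold normal form holds. By parametric transversality, for almost every $(w',a)$ no singular point outside that neighbourhood lies over $x(w',a)$. The fold over $x(w',a)$ is then simple. Apply the slicing principle once more. ∎

### 5.3 A visible torus is determined by quadratic observables

**Proposition 5.** Let $\Lambda$ be a visible KAM torus. Let $\nu$ be a probability measure on $S^*M$ that is invariant under the flow and under $\xi\mapsto-\xi$. If $\nu(q)=\mu_\Lambda(q)$ for every $q\in\mathcal Q$, then $\nu=\hat\mu_\Lambda$.

*Proof.* It suffices to show that every such $\nu$ gives positive mass to $\Lambda\cup-\Lambda$. Indeed, unique ergodicity gives $\nu=b\hat\mu_\Lambda+\nu'$, where $\nu'$ gives that set no mass. If $b<1$, then $\nu'/(1-b)$ satisfies the same hypotheses, which is a contradiction.

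For a unit covector field $\xi_0(x)$ put
$$q=p-\langle\xi,\xi_0(x)\rangle^2\ge0 .$$
On $S^*M$ this vanishes exactly at $\xi=\pm\xi_0(x)$. If $\Lambda$ is the graph of $\xi_0$, then $\nu(q)=0$ and we are done.

Otherwise let $z$ be a simple fold. Use coordinates $(w',\varrho)$ on $M$ in which $\varrho\circ\pi=w_n^2$ on $\Lambda$ near $z$. The Jacobian has a simple zero along the orbit, so $H_pw_n\ne0$ at $z$. Therefore $H_p^2\varrho=2(H_pw_n)^2>0$ at $z$, and $H_p^2\varrho>0$ on a neighbourhood of $\pm z$ in $S^*M$.

Choose $\xi_0$ near $\pi(z)$ so that on $\{\varrho=0\}$ it is the covector of the fold point. Fix a small $\epsilon_0$, and put
$$A_\delta=\pi^{-1}\{|w'|<\epsilon_0,\ 0<\varrho<\delta\}.$$
The folded sheet contributes mass comparable to $\delta^{1/2}$ to $\mu_\Lambda(A_\delta)$, and $q=O(\delta)$ on it. The other sheets are regular and contribute mass $O(\delta)$. The hypothesis extends to quadratic forms with bounded Borel coefficients, so
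$$\nu(A_\delta)\ge c\,\delta^{1/2},\qquad\int_{A_\delta}q\,d\nu=O(\delta).$$
By Markov's inequality, the set $G_\delta=A_\delta\cap\{q<\delta^{1/4}\}$ has $\nu(G_\delta)\ge\frac c2\delta^{1/2}$ for small $\delta$. It lies near $\pm z$, and within distance $o(1)$ of $\Lambda\cup-\Lambda$.

Along an orbit that meets $G_\delta$, the function $\varrho$ is uniformly convex for a fixed time $t_0$ in both directions. During that time the orbit spends at most $C\delta^{1/2}$ in $G_\delta$. Invariance of $\nu$ gives
$$t_0\,\nu(G_\delta)\le C\delta^{1/2}\,\nu\Big(\bigcup_{0\le t\le t_0}e^{-tH_p}G_\delta\Big).$$
So all neighbourhoods of $\Lambda\cup-\Lambda$ have $\nu$-mass bounded below by one positive constant. Hence $\nu(\Lambda\cup-\Lambda)>0$. ∎

## 6. Close eigenvalues have the same velocity

Let $\Delta_s$ act on half-densities, so that the Hilbert space does not depend on $s$. Then $\partial_k\Delta_s$ is a second-order operator with principal symbol $q_k$.

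**Proposition 6.** For almost every $s$ and every $k$ there is a constant $C$ with the following property. If $\lambda\ge1$ and $u,v$ are unit vectors in the spectral subspace of $\Delta_s$ for the window $[\lambda^2-\lambda^{-12n},\lambda^2+\lambda^{-12n}]$, then
$$|\langle\partial_k\Delta_s\,u,u\rangle-\langle\partial_k\Delta_s\,v,v\rangle|\le C .$$

*Proof.* Vary only $t=s_k$, and write $A(t)$ for the resulting analytic family. Its ordered eigenvalues satisfy $1+E_j\le Cj$. By Rellich's theorem they are made up of analytic branches, and distinct branches meet only at a countable set of $t$. Away from that set, the compression of $A'$ to the eigenspace of $E_j$ is the scalar $E_j'$.

Write $A'_{il}$ and $A''_{il}$ for matrix elements in an eigenbasis, and put $\Sigma_j=E_1+\dots+E_j$. Then $|\Sigma_j'|\le Cj^2$. Second-order perturbation theory gives
$$\Sigma_j''=\sum_{i\le j}A''_{ii}-2\sum_{\substack{i\le j<l\\E_i\ne E_l}}\frac{|A'_{il}|^2}{E_l-E_i}.\tag{7}$$
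The first sum is $O(j^2)$. At crossings, $\Sigma_j'$ can only jump downwards, because $\Sigma_j$ is locally a minimum of finitely many analytic functions. It follows that $\Sigma_j'$ has total variation $O(j^2)$.

Let $\gamma_j=E_{j+1}-E_j$. Let $D_j$ be the last sum in (7) when $\gamma_j>0$, and $0$ otherwise. Then $\int D_j\,dt=O(j^2)$.

Since $\gamma_j=\Sigma_{j+1}-2\Sigma_j+\Sigma_{j-1}$, the derivative $\gamma_j'$ also has total variation $O(j^2)$. Integration by parts gives, uniformly for $0<\epsilon<1$,
$$\int\frac{\gamma_j'^{\,2}}{\sqrt{\gamma_j+\epsilon}}\,dt=\Big[2\gamma_j'\sqrt{\gamma_j+\epsilon}\Big]-2\int\sqrt{\gamma_j+\epsilon}\;d\gamma_j'=O(j^{5/2}).$$
Let $\epsilon\to0$, multiply both integral bounds by $j^{-4}$, and sum over $j$. For almost every $s$ we obtain, for all $j$,
$$D_j\le Cj^4,\qquad|\gamma_j'|\le Cj^2\gamma_j^{1/4}.$$

The eigenvalues in the window have indices at most $J=C\lambda^n$, and the window has width $O(J^{-12})$. Consider the compression of $A'$ to its spectral subspace. Consecutive diagonal entries differ by $O(J^{-1})$, so all diagonal entries agree up to $O(1)$.

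If $E_i<E_l$ lie in the window, choose $j$ with $i\le j<l$ and $\gamma_j>0$. Then $|A'_{il}|^2\le D_j(E_l-E_i)=O(J^{-8})$. The matrix has size at most $J$, so it is a scalar plus an operator of norm $O(1)$. ∎

## 7. Proof of Theorem B

**Exhausting the KAM set.** Enumerate the patches of Lemma 1. From each label set, remove the labels of tori that are not visible. By Proposition 4 these labels form a null set, so by Lemma 2(a) their tori have total volume zero for almost every $s$. Also remove the labels of tori $\Lambda$ such that $\Lambda$ or $-\Lambda$ occurs in an earlier patch. Exhaust the remaining Borel sets, up to null sets, by compact subsets.

This gives an increasing sequence of disjoint finite families of patches, all of whose tori are visible. Let $W_m(s)\subset S^*M$ be the union of the tori of the $m$-th family and their negatives. It is compact, and $\mu(\mathcal R\setminus W_m(s))\to0$ for almost every $s$.

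Fix such an $s$ for which Proposition 6 holds and for which Proposition 3 holds for every family.

**One family.** Write $W=W_m(s)$. To each $c\in\mathcal L(s)$ attach the window of Proposition 6 centred at $\lambda^2=K(c,s)$. Attach also a torus $\Lambda(c)$ whose label is nearest to $c/|c|$.

By Proposition 3 and the volume formula after Lemma 2, the numbers $wK(c,s)^{n/2}$ are Poissonian of intensity $\mu(W)/2$. The Poisson process has no multiple points. So, after discarding a set of $c$ of intensity zero, the windows are pairwise disjoint.

Up to an error $O(|c|^{-\infty})$ in $H^2$, both $v_c$ and $\bar v_c$ lie in the spectral subspace of the window. They are asymptotically orthogonal, because they concentrate on disjoint tori. So each window with $|c|$ large contains at least two eigenvalues.

We claim that *every* eigenfunction $u_j$ in the window of $c$ satisfies
$$\nu_j-\hat\mu_{\Lambda(c)}\to0\qquad(c\to\infty).\tag{8}$$
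Pass to a subsequence along which $c/|c|\to y$ and $\nu_j\to\nu$. The limit $\nu$ is flow-invariant, and it is even because $u_j$ is real. Apply Proposition 6 to $u_j$ and the normalised projection of $v_c$, and divide by $\lambda^2$. This gives $\nu(q_k)=\mu_{\Lambda_{y,s}}(q_k)$ for every $k$. By density and Proposition 5, $\nu=\hat\mu_{\Lambda_{y,s}}$. This proves (8). It also shows that $\hat\mu_\Lambda$ is a quantum limit for every torus $\Lambda$ of the family.

The local Weyl law states that $J^{-1}\sum_{j\le J}\nu_j\to\mu$. Test it against continuous functions $0\le a\le1$ that equal $1$ on $W$. By (8), the indices of all eigenvalues lying in windows have upper density at most $\mu(W)$.

But the disjoint windows, with two eigenvalues each, already account for density $\mu(W)$. So, after discarding another set of intensity zero, each window contains exactly two eigenvalues. Let $\mathcal J_m$ be the set of their indices.

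For each remaining window, the spectral subspace is two-dimensional, so it is within $O(|c|^{-\infty})$ of the span of $v_c$ and $\bar v_c$. Both eigenvalues are therefore $K(c,s)+O(|c|^{-\infty})$. This proves assertions 1 and 3 for $\mathcal J_m$, with $W$ in place of $\mathcal R$.

Any limit of $J^{-1}\sum_{j\le J,\,j\in\mathcal J_m}\nu_j$ is dominated by $\mu$, is carried by $W$, and has mass $\mu(W)$. So it equals $\mu|_W$.

**Passing to the whole KAM set.** Choose $J_m\to\infty$ so quickly that, beyond index $J_m$, the estimates and limits just proved for $\mathcal J_m$ hold with error at most $1/m$. We require this for the first $m$ members of countable convergence-determining families of test functions, and for the first $m$ powers of $\lambda$ in the $O(\lambda^{-\infty})$ estimates. We also require $J_{m+1}/J_m\to\infty$.

Let $\mathcal J$ consist of the pairs of $\mathcal J_m$ that lie in $[J_m,J_{m+1})$, for all $m$. Since $\mu|_{W_m}\to\mu|_{\mathcal R}$ in total variation, $\mathcal J$ has density $\beta$. It satisfies assertions 1 and 3 and the first limit in assertion 2. The second limit follows from the local Weyl law.

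Finally, suppose that $\beta<1$ and that $\mu'=\mu|_{S^*M\setminus\mathcal R}/(1-\beta)$ is ergodic. Consider any limit of the empirical distributions of the measures $\nu_j$, $j\notin\mathcal J$. It is carried by invariant probability measures and has barycentre $\mu'$. An ergodic measure is an extreme point, so this limit is the point mass at $\mu'$. Hence $\nu_j\to\mu'$ along a subset of $\mathbb N\setminus\mathcal J$ of full relative density. ∎
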